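\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\g}{\mathfrak g}
\renewcommand{\k}{\mathfrak k}
\renewcommand{\b}{\mathfrak b}
\renewcommand{\t}{\mathfrak t}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathcal N}
\newcommand{\FF}{\mathsf F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Jordan decomposition for quantum groups]{Jordan decomposition and simple modules for quantum groups at roots of unity}
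\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simple modules of a De Concini--Kac quantum group at a root of unity of odd order (prime to $3$ in type $G_2$), and we express their dimensions and the Cartan invariants in terms of Lusztig's canonical bases. All conjugacy classes and all blocks are covered. The main step is a Jordan decomposition theorem: up to Morita equivalence, a block attached to $g\in G$ depends only on the root system of the centralizer of the semisimple part of $g$, on the unipotent part of $g$, and on a facet of an alcove. The regular blocks are Morita equivalent to fibers of the noncommutative Springer resolution of the centralizer. This proves Lusztig's multiplicity conjecture for non--restricted modules, including the case of exceptional conjugacy classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simply connected complex semisimple group with Lie algebra $\g$, maximal torus $T$ and root system $\Phi$, and let $D$ be the number of positive roots. Let $\e$ be a primitive root of unity of odd order $\ell>1$, prime to $3$ if $G$ has a factor of type $G_2$. We impose no other condition on $\ell$.

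The simply connected De Concini--Kac quantum group $U=U_\e(\g)$ is a finite free module over a central subalgebra $Z_0$. Hence every simple $U$--module is a module over one of the finite--dimensional algebras $U_\eta=U/U\ker\eta$, $\eta\in\Spec Z_0$. De Concini, Kac and Procesi \cite{DKP1} constructed a covering $\pi$ of a big cell of $G$ by $\Spec Z_0$ and showed that $U_\eta$ is governed by the conjugacy class $\mathcal O$ of $g=\pi(\eta)$. The basic problem of the theory is to find the simple $U_\eta$--modules and their dimensions.

When the centralizer of the semisimple part of $g$ is a Levi subgroup, parabolic induction reduces this problem to the centralizer \cite{DK2}. In general the centralizer has no counterpart among the subalgebras of $U$, and the reduction stops at the so--called exceptional elements. Sevostyanov introduced q-W algebras in \cite{S1} as a tool which applies to all conjugacy classes. Under restrictions on $\ell$ he showed in \cite{S2} that $U_\eta$ is an algebra of matrices of size $\ell^{\frac12\dim\mathcal O}$ over a reduced q-W algebra. This gives the divisibility of dimensions conjectured in \cite{DKP1}, but it does not determine the simple modules.

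A precise answer for regular blocks, in terms of canonical bases in the K--theory of Springer fibers, was conjectured by Lusztig \cite{Lu}. Its version for Lie algebras in large characteristic was proved by Bezrukavnikov and Mirkovi\'c \cite{BM}, building on \cite{BMR}. Quantum versions of the localization method of \cite{BMR} were developed by Backelin and Kremnizer \cite{BK} and by Tanisaki. In \cite{T1} Tanisaki proved Lusztig's conjecture when $g$ is unipotent and $\ell$ is a prime power, prime to the order of the center of $G$ and not smaller than the Coxeter number. In type $A$ he removed the prime power condition \cite{T2}. The introduction of \cite{T1} records that the case of a centralizer which is not a Levi subgroup is open, and that the treatment of singular blocks of Lie algebras does not carry over. More recently Vu \cite{V} related the principal block of quantum Harish-Chandra bimodules to the noncommutative Springer resolution.

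In this paper we solve the problem for all conjugacy classes, all blocks and all $\ell$ as above. After conjugation we may write $g=s\exp e$, where $s\in T$ and $e$ is a nilpotent element of the derived subalgebra $\k$ of the centralizer of $s$ in $\g$. The root system of $\k$ is
$$
\Psi=\{\alpha\in\Phi:\alpha(s)=1\}.
$$
The Harish-Chandra center splits $U_\eta$ into blocks $U_\eta^\tau$, where $\tau\in T$ satisfies $\tau^\ell=s$ and is taken up to the action of the Weyl group of $\Psi$. We call $x\in\mathbb Q\Psi$ a parameter of $U_\eta^\tau$ if $\ell x$ belongs to the weight lattice of $\Psi$ and
\begin{equation}\label{param}
\alpha(\tau)=\e^{2\ell(x,\alpha)}\quad\mbox{for all }\alpha\in\Psi.
\end{equation}
Every block has a parameter in the closure of the fundamental alcove, which is given by the inequalities $0<\langle x,\alpha^\vee\rangle<1$, $\alpha\in\Psi_+$. Let $W_x$ be the group generated by the reflections $s_\alpha$, $\alpha\in\Psi$, for which $\langle x,\alpha^\vee\rangle\in\ZZ$.

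Let $\A$ be the noncommutative Springer resolution of \cite{BM}, in the version which is derived equivalent to the Grothendieck resolution $\widetilde\k$ of $\k$, and let $\A_e$ be its fiber at $e\in\k$. Denote by $\mathbf B_e$ the set of simple $\A_e$--modules and by $c_{bb'}$ the Cartan invariants of $\A_e$. Each $b\in\mathbf B_e$ corresponds to a complex $\mathcal F_b$ of coherent sheaves on $\widetilde\k$ supported on the Springer fiber of $e$. It is proved in \cite{BM} that these complexes give Lusztig's canonical basis and that the $c_{bb'}$ are the multiplicities predicted in \cite{Lu}. Let $d_b$ be the Hilbert polynomial of $\mathcal F_b$, that is, the polynomial on $\mathbb Q\Psi$ whose value at an integral weight $\mu$ is
$$
d_b(\mu)=\chi(\widetilde\k,\mathcal F_b\otimes\mathcal O(\mu)).
$$

\begin{theorem}\label{main}
Let $\pi(\eta)=s\exp e$, and let $U_\eta^\tau$ be a block with a parameter $x$ in the closed fundamental alcove of $\Psi$.

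(i) Up to Morita equivalence $U_\eta^\tau$ depends only on $\Psi$, on the orbit of $e$ and on the facet containing $x$. In particular, it is Morita equivalent to a block of $U_\e(\k)$ attached to an element whose semisimple part is central.

(ii) If $x$ lies in the interior of the alcove then $U_\eta^\tau$ is Morita equivalent to $\A_e$.

(iii) For every $x$ the simple $U_\eta^\tau$--modules $L_b$ are labeled by those $b\in\mathbf B_e$ for which $d_b(x)\neq0$. If $P_b$ is the projective cover of $L_b$ then
$$
\dim L_b=\ell^D d_b(x),\qquad [P_b:L_{b'}]=\frac{c_{bb'}}{|W_x|}.
$$
\end{theorem}

Part (ii) proves Lusztig's multiplicity conjecture for all regular blocks and settles the case left open in \cite{T1}. Parts (i) and (iii) also apply when $\ell$ is too small for regular blocks to exist, and when $\ell$ is divisible by bad primes. In the situation of \cite{S2} the theorem classifies the irreducible representations of the reduced q-W algebra; their dimensions are the nonzero numbers $\ell^{D-\frac12\dim\mathcal O}d_b(x)$.

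The idea of recovering a block from a deformation which is understood in codimension one is due to Andersen, Jantzen and Soergel \cite{AJS}, who used it for restricted modules. Related uniqueness theorems for highest weight categories were proved by Fiebig \cite{F} and Losev \cite{Lo}. Restriction to a slice at a regular element was used for Harish-Chandra bimodules in \cite{BR} and \cite{V}.

Our argument deforms a block along a whole Borel subalgebra of $\k$. We call the resulting structure a Verma order. It is an Azumaya algebra over the regular locus, and it is controlled by root systems of rank one at the remaining points of codimension two. By gluing Verma modules we obtain a bimodule relating two Verma orders, which may come from different groups and different roots of unity. A depth argument then shows that this bimodule is projective everywhere. No embedding of $U_\e(\k)$ into $U$ and no localization theorem for quantum groups is needed. Part (i) uses only the classical structure theory. Parts (ii) and (iii) also use \cite{BMR,BM}, and they do not rely on \cite{T1,T2,V}.

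\section{Notation}\label{notation}

Fix a root system $\Psi$ with positive roots $\Psi_+$ and Weyl group $W$. Let $\k$ be the corresponding semisimple Lie algebra, $\b=\t\oplus\n$ its positive Borel subalgebra and $X_\beta\in\n$ the root vectors. The affine Weyl group $W_a=W\ltimes\ZZ\Psi$ acts on $V=\mathbb Q\Psi$. Facets are taken with respect to the hyperplanes $\langle y,\alpha^\vee\rangle=m$, $m\in\ZZ$. The stabilizer of $x\in V$ in $W_a$ projects isomorphically onto $W_x$. We write $\overline y$ for the class of $y\in V$ modulo $\ZZ\Psi$ and put
$$
\Omega_x=W_ax/\ZZ\Psi\simeq W/W_x.
$$
If a root $\alpha\in\Psi_+$ is fixed and $m-1<\langle y,\alpha^\vee\rangle<m$, we denote by $y^+$ the reflection of $y$ in the hyperplane $\langle\cdot,\alpha^\vee\rangle=m$. Thus $y^{++}=y+\alpha$.

Let $S$ be the completion of $\CC[\t]$ at zero, and let $R=S\otimes\CC[\n]$. We grade $R$ by $V$ so that $S$ has degree $0$ and the coordinate dual to $X_\beta$ has degree $-\beta$. All modules are finitely generated. For a graded module $M$ we denote by $M\langle\nu\rangle$ the same module with degrees raised by $\nu$. The ring $R$ has a unique maximal graded ideal, so the graded Nakayama lemma applies and graded projective $R$--modules are free. Reflexive means reflexive over $R$. Recall that a reflexive module is the intersection of its localizations at primes of height at most one.

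A prime of $R$ is called regular if it maps to the set of regular elements of $\k$. Let $e_0$ be the sum of the simple root vectors and $o$ the corresponding maximal ideal of $R$. Restriction to $e_0+\t$ is a homomorphism $\kappa:R\to S$. For $\alpha\in\Psi_+$ let $k_\alpha$ be an algebraic closure of the fraction field of $S/\alpha$. Choose a faithfully flat local extension $S_\alpha=k_\alpha[[\alpha]]$ of the localization $S_{(\alpha)}$, and put $R_\alpha=S_\alpha\otimes_SR$.

\begin{lemma}\label{primes}
A prime $\p\subset R$ of height at most two satisfies one of the following conditions: (a) $\p\subset o$; (b) $\p$ contains no root; (c) $\p\cap S=\alpha S$ for some $\alpha\in\Psi_+$. In cases (a) and (b) it is regular. A prime of height at most one satisfies (a) or (b).
\end{lemma}

\begin{proof}
If $\p\cap S$ has the same height as $\p$ then $\p=(\p\cap S)R\subset o$. Otherwise $\p\cap S$ has height at most one, and it is zero if $\p$ has height one. The element $e_0$ is regular, and in case (b) the corresponding point of $\k$ is regular semisimple.
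\end{proof}

Put $C_x=S\otimes_{S^W}S^{W_x}$. This is a complete local ring, free over $S$. For $y\in wx+\ZZ\Psi$ define $\chi_y:C_x\to S$ by $\chi_y(a\otimes f)=a\,w(f)$. It is well known that the maps $\chi_y$ give an isomorphism
\begin{equation}\label{gkm}
C_x\simeq\Big\{(c_{\overline y})\in\prod_{\Omega_x}S:~c_{\overline y}\equiv c_{s_\alpha\overline y}\ ({\rm mod}\ \alpha)\mbox{ for all }\overline y\mbox{ and }\alpha\Big\}.
\end{equation}
The subgroup $W_x$ need not be parabolic here. Indeed, both sides are reflexive over $S$, and at a prime of height one the assertion reduces to the case of a group of order at most two. In particular, $C_x\otimes_SS_\alpha$ is a product of factors labeled by the orbits of $s_\alpha$ in $\Omega_x$. The factor of a fixed point is $S_\alpha$, and that of an orbit with two elements is
$$
C^{(2)}=\{(a,b)\in S_\alpha\times S_\alpha:a\equiv b\ ({\rm mod}\ \alpha)\}.
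$$
The class $\overline y$ is fixed if and only if $\langle y,\alpha^\vee\rangle\in\ZZ$.

We shall also need the following standard fact.

\begin{lemma}\label{depth}
Let $0\to M_2\to M_1\to M_0$ be an exact sequence of $R$--modules in which $M_2$ is projective, $M_1$ is reflexive and $M_0$ is torsion free. If $M_1\to M_0$ is surjective at all primes of height at most two then it is surjective.
\end{lemma}

\begin{proof}
Otherwise localize at a minimal prime of the cokernel. The local ring is regular of dimension at least three, so the image of $M_1$ has depth at least two. Hence every extension of a module of finite length by this image splits. Then $M_0$ contains the cokernel, which is impossible.
\end{proof}

\section{Quantum groups at roots of unity}

In this section we collect the facts about $U$ which will be used later.

Normalize the invariant form so that short roots of each simple factor of $\g$ have square length $2$. The algebra $U$ has generators $E_i$, $F_i$ and $K_\mu$, where $\mu$ runs over the weight lattice, and it is graded by $\ZZ\Phi$. Let $U^0$ be the span of the $K_\mu$. The subalgebra $Z_0$ is generated by the elements $K_\mu^\ell$ and by the $\ell$--th powers of the root vectors $E_\beta,F_\beta$. The ordered monomials with exponents smaller than $\ell$ form a basis of $U$ over $Z_0$.

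The Harish-Chandra center $Z_1$ is the algebra of functions on $T/W_G$, where $W_G$ is the Weyl group of $G$. On a module with highest weight $\Lambda$ it acts by evaluation at the point $\tau_\Lambda\in T$ given by
\begin{equation}\label{HC}
\mu(\tau_\Lambda)=\Lambda(K_{2\mu})\e^{2(\rho_G,\mu)},
\end{equation}
where $\rho_G$ is the half--sum of the positive roots of $G$. Conventions for $\pi$ differ by inversion and by the Chevalley involution. We fix them as in the next proposition, where $B$ is the positive Borel subgroup of $G$.

\begin{proposition}{\bf (\cite{DKP1}, Sections 3--6)}\label{dkp}
There is an unramified covering $\pi$ of a big cell of $G$ by $\Spec Z_0$ with the following properties.

(i) The subvariety $\pi^{-1}(B)$ is given by the equations $E_\beta^\ell=0$. On it the character $\mu$ of $B$ pulls back to $K_{2\mu}^\ell$. Functions of weight $\nu$ for conjugation by $T$ pull back to elements of degree $\ell\nu$.

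(ii) The limit of $[E_i^\ell,\cdot]/(q-\e)$ as $q\to\e$ is a derivation of $U$ which kills $Z_1$. After multiplication by a nonzero constant and a power of $K_{\alpha_i}^\ell$, it acts on $Z_0$ as the lift of the vector field of conjugation by the $i$--th simple root vector of $\g$.

(iii) The center of $U$ is $Z=Z_0\otimes_{\CC[T/W_G]}Z_1$. Here $\Spec Z_0$ maps to $T/W_G$ through the adjoint quotient of $G$, and $\Spec Z_1$ maps to it by $\tau\mapsto\tau^\ell$.

(iv) If $g'$ lies in the big cell and is conjugate to $\pi(\eta)$ then $U_\eta\simeq U_{\eta'}$ as $Z_1$--algebras for some $\eta'\in\pi^{-1}(g')$.
\end{proposition}

The next statement goes back to \cite{DKP2}; see also \cite{LTV}. We include a proof to show that it needs no further assumption on $\ell$.

\begin{lemma}\label{azumaya}
At the points of $\Spec Z$ lying over regular elements of $G$ the algebra $U$ is an Azumaya algebra of degree $\ell^D$ over $Z$.
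\end{lemma}

\begin{proof}
These points are smooth, because $T/W_G$ is smooth and the adjoint quotient map is smooth at regular elements \cite{St}. Being free over $Z_0$, the module $U$ is maximal Cohen--Macaulay over $Z$. So it is locally free at these points, of rank $\ell^{2D}$. Among them, the Azumaya property fails exactly where the determinant of $U\otimes_ZU^{opp}\to\End_ZU$ vanishes. Hence we may ignore subsets of codimension two.

By Proposition \ref{dkp} (iv) we may therefore assume that $\pi(\eta)\in B$ is regular, its semisimple part lies in $T$, and the centralizer of that semisimple part is a standard Levi subgroup of semisimple rank $r\leq1$. By \cite{DK2} every simple $U_\eta$--module is then parabolically induced from a simple module for this Levi subalgebra. The latter has dimension $\ell^r$ by the representation theory of $U_\e(\mathfrak{sl}_2)$. Thus all simple $U_\eta$--modules have dimension $\ell^D$, and the fibers of $U$ over $Z$ are matrix algebras.
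\end{proof}

Let $k\supset\CC$ be a field and $\Lambda:U^0\to k$ a character. The baby Verma module $\overline\Delta(\Lambda)$ is the quotient of the Verma module by the action of all $F_\beta^\ell$. It is graded by $\ZZ\Phi$ and has a unique simple quotient $L(\Lambda)$.

\begin{proposition}{\bf (\cite{AJS}, Sections 4--6)}\label{ajs}
Suppose that $\alpha$ is the only positive root with $\alpha(\tau_\Lambda)^\ell=1$, and write $\alpha(\tau_\Lambda)=\e^{j(\alpha,\alpha)}$ with $0<j\leq\ell$. Then
$$
{\rm ch}\,L(\Lambda)=\frac{1-e^{-j\alpha}}{1-e^{-\ell\alpha}}\,{\rm ch}\,\overline\Delta(\Lambda).
$$
\end{proposition}

Recall the reason. The module $L(\Lambda)$ is the image of a composition of maps between twisted baby Verma modules, one for each positive root, and each of these maps is induced from rank one. The map attached to a root other than $\alpha$ is an isomorphism. The map attached to $\alpha$ is induced from a map of rank $j$ between two modules of dimension $\ell$.

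\section{Verma orders}\label{orders}

In this section we introduce the algebras which will be compared, and we describe them at the primes of type (c) in Lemma \ref{primes}.

Let $x\in V$ and let $A$ be a graded algebra over $R\otimes_SC_x$ which is free of finite rank over $R$. Suppose that graded $A$--modules $\Delta(y)$, $y\in W_ax$, are given. We assume that they are free over $R$ of the same rank $n$, that $C_x$ acts on $\Delta(y)$ through $\chi_y$, and that $\Delta(y+\nu)=\Delta(y)\langle\nu\rangle$ for $\nu\in\ZZ\Psi$. A Verma flag is a finite filtration, not necessarily graded, whose successive quotients are modules $\Delta(y)$. Put $\overline\Delta_\alpha(y)=\Delta(y)\otimes_Rk_\alpha$, where the coordinates on $\n$ are sent to zero.

\begin{definition}
The algebra $A$, with the modules $\Delta(y)$, is a Verma order of type $x$ if the following conditions hold.

(O1) At regular primes of $R$ it is an Azumaya algebra of degree $n$ over $R\otimes_SC_x$.

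(O2) Some projective generator has a Verma flag, and each $\Delta(y)$ is the top quotient in a Verma flag of a projective module.

(O3) For $\beta\in\Psi_+$ the derivation of $R$ given by the adjoint action of $X_\beta$ extends to a $C_x$--linear derivation $\partial_\beta$ of $A$ of degree $\beta$. There are operators $\partial_\beta$ of degree $\beta$ on the modules $\Delta(y)$, compatible with the shifts by $\ZZ\Psi$, which satisfy the Leibniz rule.

(O4) Let $\alpha\in\Psi_+$. If $\langle y,\alpha^\vee\rangle\in\ZZ$ then $\overline\Delta_\alpha(y)$ is simple. Otherwise $\overline\Delta_\alpha(y)$ has a unique simple quotient $L_\alpha(y)$, there is a graded exact sequence
$$
0\to L_\alpha(y)\to\overline\Delta_\alpha(y^+)\to L_\alpha(y^+)\to0,
$$
and $L_\alpha(y)$, $L_\alpha(y^+)$ are not isomorphic as ungraded modules.
\end{definition}

Let $A$ be a Verma order. The algebra $A_\alpha=A\otimes_RR_\alpha$ is a product of factors labeled by the orbits of $s_\alpha$ in $\Omega_x$. The factor of a fixed point $\overline y$ is $\End_{R_\alpha}(\Delta(y)\otimes_RR_\alpha)$. Indeed, it is free of rank $n^2$ by (O1), and it maps onto this matrix algebra by (O4) and the Nakayama lemma. The other factors are described by the next proposition.

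\begin{proposition}\label{glue}
Let $\alpha\in\Psi_+$ and $\langle y,\alpha^\vee\rangle\notin\ZZ$.

(i) The $R/\alpha$--module $\Hom_A(\Delta(y)/\alpha,\Delta(y^+)/\alpha)$ is free with one generator $\varphi_y$ of degree $0$. The map $\varphi_y$ commutes with all $\partial_\beta$ and is an isomorphism at regular primes.

(ii) The $A_\alpha$--module
$$
P(y)=\{(a,b)\in(\Delta(y)\oplus\Delta(y^+))\otimes_RR_\alpha:~b\equiv\varphi_y(a)\ ({\rm mod}\ \alpha)\}
$$
is projective, and $P(y)\oplus P(y^+)$ is a generator for the corresponding factor of $A_\alpha$.

(iii) The composition $\varphi_{y^+}\varphi_y$ is multiplication by a nonzero element $r_\alpha\in R/\alpha$. Up to a unit of $S/\alpha$ this element depends only on $\alpha$, and not on $A$ or $y$.
\end{proposition}

\begin{proof}
Denote the module in (i) by $H$. It is the kernel of a map between free $R/\alpha$--modules, so it is reflexive over $R/\alpha$. Since $\chi_y\equiv\chi_{y^+}$ modulo $\alpha$, at regular primes the modules $\Delta(y)/\alpha$ and $\Delta(y^+)/\alpha$ split the same Azumaya algebra. So $H$ has rank one, and at such a prime any generator of $H$ is an isomorphism. The ring $R/\alpha$ is factorial. Hence $H$ is free, with a homogeneous generator $\varphi_y$.

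Now extend scalars to $R_\alpha$, and let $P$ be the graded projective cover of $L_\alpha(y)$. It exists because $S_\alpha$ is complete. By (O4) the modules $\Hom(P,\Delta(y))$ and $\Hom(P,\Delta(y^+))$ are free of rank one over $R_\alpha$, with generators $f$ and $f^+$ of degree $0$, and $f$ is surjective.

At a regular prime, after splitting the Azumaya algebra, $P$ corresponds to a free module of rank one over $R_\alpha\otimes_{S_\alpha}C^{(2)}$. The maps $f$ and $f^+$ correspond, up to units, to its two projections. Therefore $f^+$ maps $\ker f$ isomorphically onto $\alpha\Delta(y^+)$ at all primes of height one. Both modules are free, so this holds globally. Consequently $(f,f^+)$ identifies $P$ with the set of pairs $(a,b)$ such that $b\equiv\varphi(a)$ modulo $\alpha$, for a map $\varphi\in H\otimes_RR_\alpha$ of degree $0$.

Write $\varphi=c\varphi_y$, where $c\in k_\alpha[\n]$ is homogeneous. The map $P\to\overline\Delta_\alpha(y^+)$ induced by $f^+$ is nonzero, so $c$ is a nonzero constant. Thus $\varphi_y$ has degree $0$ and $P\simeq P(y)$. The commutator of $\partial_\beta$ with $\varphi_y$ is an element of $H$ of degree $\beta$, so it is zero. This proves (i). By (O2) and (O4), up to shifts the only graded simple modules of the factor in question are $L_\alpha(y)$ and $L_\alpha(y^+)$. This proves (ii).

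By (O1) and reflexivity $\End_A(\Delta(y)/\alpha)=R/\alpha$. So $\varphi_{y^+}\varphi_y$ is multiplication by an element of degree $-\alpha$ which is invertible at regular primes. The ring $R/\alpha$ has only one nonregular prime of height one. Indeed, the primes extended from $S/\alpha$ are regular, and for generic $t\in\ker\alpha$ the nonregular elements of $t+\n$ form a single orbit of $\exp\n$, that of $t$. Our element is therefore a unit times a power of the equation of this prime. The exponent is determined by the degree, and all units of $R/\alpha$ lie in $S/\alpha$.
\end{proof}

Note that multiplying $\varphi_y$ by a unit of $S/\alpha$ does not change the isomorphism class of $P(y)$.

\section{Comparison theorem}

In this section we prove that a Verma order is determined, up to Morita equivalence, by the facet of its type.

Let $A$ and $A'$ be Verma orders of types $x$ and $x'$, where $x'$ lies in the closure of the facet of $x$. Then $W_x\subset W_{x'}$, and $C_x$ is a free $C_{x'}$--module. For $y=wx$, $w\in W_a$, put $y'=wx'$. Let
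$$
A''=A'\otimes_{C_{x'}}C_x.
$$
Denote by $\Delta''(y)$ the $A'$--module $\Delta'(y')$, regarded as an $A''$--module through $\chi_y$. The algebra $A''$ and these modules satisfy (O1) and (O3).

\begin{theorem}\label{comp}
There is a graded $R$--linear $(A,A'')$--bimodule $\N$ which is projective over $A$ and satisfies
$$
\End_A(\N)^{opp}=A'',\qquad \Hom_A(\N,\Delta(y))\simeq\Delta''(y)
$$
as graded algebras and graded modules. If $x$ and $x'$ lie in the same facet then $\N$ is a Morita equivalence between $A$ and $A'$.
\end{theorem}

First we construct $\N$. An edge is a pair consisting of a root $\alpha\in\Psi_+$ and an orbit of $s_\alpha$ in $\Omega_x$ with two elements. For every edge choose $y$ such that the orbit is $\{\overline y,\overline{y^+}\}$ and, for some integer $m$,
$$
m-1<\langle y,\alpha^\vee\rangle<m,\qquad m-1<\langle y',\alpha^\vee\rangle\leq m.
$$
This is possible: if $\langle y',\alpha^\vee\rangle=m-1$, replace $y$ by $y^+$. We call the edge collapsed if $\langle y',\alpha^\vee\rangle=m$. In that case $(y^+)'=y'$, and otherwise $(y^+)'=(y')^+$.

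To each edge we attach maps of degree $0$,
$$
\varphi:\Delta(y)/\alpha\to\Delta(y^+)/\alpha,\qquad\varphi'':\Delta''(y)/\alpha\to\Delta''(y^+)/\alpha.
$$
Here $\varphi=\varphi_y$. The map $\varphi''$ is the identity if the edge is collapsed, and otherwise it is the map $\varphi_{y'}$ for $A'$. It is $A''$--linear because $\chi_y\equiv\chi_{y^+}$ modulo $\alpha$.

We normalize these maps along $e_0+\t$. By (O1) the algebra $\kappa^*A=A\otimes_{R,\kappa}S$ is an Azumaya algebra over the complete local ring $C_x$, whose residue field is $\CC$. So $\kappa^*A\simeq\Mat_n(C_x)$. For each $\overline y\in\Omega_x$ choose an isomorphism of $\kappa^*\Delta(y)$ with the module $S^n$ on which this algebra acts through $\chi_y$. Then each $\kappa^*\varphi$ is multiplication by a unit of $S/\alpha$, and we rescale $\varphi$ to make this unit equal to $1$. We do the same for $A''$ and the maps $\varphi''$.

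The graded module $\Hom_R(\Delta''(y),\Delta(y))$ depends only on $\overline y$. Define
\begin{equation}\label{defN}
\N=\Big\{(f_y)\in\bigoplus_{\overline y\in\Omega_x}\Hom_R(\Delta''(y),\Delta(y)):~f_{y^+}\varphi''\equiv\varphi f_y\ ({\rm mod}\ \alpha)\mbox{ for all edges}\Big\}.
\end{equation}
This is a graded $(A,A'')$--bimodule. It is reflexive, since it is cut out of a free module by conditions at primes of height one.

\begin{lemma}\label{invert}
At the primes of types (a) and (b) in Lemma \ref{primes} the bimodule $\N$ is invertible, and the evaluation maps $\N\otimes_{A''}\Delta''(y)\to\Delta(y)$ are isomorphisms.
\end{lemma}

\begin{proof}
At a prime containing no root we have $A=\prod\End_R\Delta(y)$ and $A''=\prod\End_R\Delta''(y)$, and the conditions in (\ref{defN}) are empty. It remains to consider the completion at $o$.

An element $\xi\in\t$ acts on every graded module by $\nu(\xi)$ in degree $\nu$. These operators are derivations, and they commute with $\varphi$ and $\varphi''$. Since $[\b,e_0]=\n$, we can choose operators $\partial_1,\ldots,\partial_k$ among them and the $\partial_\beta$ whose vector fields at $e_0$ form a basis of $\n$. For an $R$--module $M$ carrying such operators consider the map
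$$
M\to(\kappa^*M)[[u_1,\ldots,u_k]],\qquad v\mapsto\kappa^*\big(e^{u_1\partial_1}\cdots e^{u_k\partial_k}v\big).
$$
These maps respect products and commute with homomorphisms which commute with the $\partial_i$. For $M=R$ we obtain, by the inverse function theorem, an isomorphism of the completion of $R$ at $o$ with $S[[u]]$. If $M$ is free over $R$ or over $R/\alpha$, the induced map on the completion is an isomorphism too, because it is the identity modulo the $u_i$.

Thus the completions of $A$ and $A''$ become $\Mat_n(C_x[[u]])$ and $\Mat_{n'}(C_x[[u]])$, where $n'$ is the rank of the modules $\Delta''(y)$. All maps $\varphi$ and $\varphi''$ become identity matrices. By (\ref{gkm}) the completion of $\N$ is $\Mat_{n\times n'}(C_x[[u]])$, and both assertions follow.
\end{proof}

For a reflexive $A''$--module $M$ let $\FF(M)$ be the double dual over $R$ of $\N\otimes_{A''}M$. By Lemmas \ref{primes} and \ref{invert} the bimodule $\N$ is invertible at all primes of height at most one. Hence $\FF$ is a fully faithful left exact functor between the categories of reflexive modules, and
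\begin{equation}\label{FDelta}
\FF(A'')=\N,\qquad\FF(\Delta''(y))=\Delta(y).
\end{equation}
The same is true after the flat extension of scalars to $R_\alpha$.

\begin{lemma}\label{subreg}
Extend scalars to $R_\alpha$.

(i) In the factor corresponding to a fixed point of $s_\alpha$, or to an edge which is not collapsed, the bimodule $\N$ is invertible.

(ii) In the factor corresponding to a collapsed edge, the module $P''=\Delta'(y')\otimes_SC^{(2)}$ is a projective generator for $A''$. The functor $\FF$ sends the projection $P''\to\Delta''(y)$ to the surjection $P(y)\to\Delta(y)$.

In particular, $\N$ is projective over $A$ at all primes of height at most two.
\end{lemma}

\begin{proof}
For a fixed point the two factors are the endomorphism algebras of $\Delta(y)$ and $\Delta''(y)$, and the factor of $\N$ is the module of all linear maps from the second to the first.

For an edge let $P''(y)\subset\Delta''(y)\oplus\Delta''(y^+)$ be given by the condition $b\equiv\varphi''(a)$ modulo $\alpha$. By (\ref{defN}) the formula $f\otimes(a,b)\mapsto(f_ya,f_{y^+}b)$ defines a map $\FF(P''(y))\to P(y)$. It is compatible with the exact sequence
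$$
0\to\alpha\Delta(y^+)\to P(y)\to\Delta(y)\to0
$$
and with the similar sequence for $P''(y)$. By Lemma \ref{invert} it is an isomorphism at primes of height one, so it is an isomorphism.

If the edge is collapsed, the factor of $A''$ is the tensor product of the endomorphism algebra of $\Delta'(y')$ with $C^{(2)}$, and $P''(y)\simeq P''$. This proves (ii).

If the edge is not collapsed, the factor of $A''$ coincides with the corresponding factor of $A'$. Let $\psi$ and $\psi''$ be the maps $\varphi_{y^+}$ and $\varphi_{(y')^+}$ for $A$ and $A'$. By Proposition \ref{glue} (iii) we can rescale $\psi''$ so that $\psi\varphi$ and $\psi''\varphi''$ are multiplication by the same element $r_\alpha$. Compose the congruence in (\ref{defN}) with $\psi$ on the left and $\psi''$ on the right, and cancel $r_\alpha$. This gives $\psi f_{y^+}\equiv f_y\psi''$. So the previous argument also shows that $\FF(P''(y^+))\simeq P(y^+)$, where $P''(y^+)$ is defined by $\psi''$. By Proposition \ref{glue} (ii) the fully faithful functor $\FF$ sends a projective generator of this factor to a projective generator. This proves (i).

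The last assertion follows from Lemmas \ref{primes} and \ref{invert} and from faithful flatness.
\end{proof}

\begin{lemma}\label{flag}
There is a projective generator $Q$ for $A''$ such that $\FF(Q)$ has a Verma flag.
\end{lemma}

\begin{proof}
Let $Q'$ be a projective generator for $A'$ with a Verma flag, and put $Q=Q'\otimes_{C_{x'}}C_x$. Then $Q$ has a filtration with quotients $\Delta'(z)\otimes_SC^z$, where $z\in W_ax'$ and $C^z=S\otimes_{\chi_z,C_{x'}}C_x$. We call it the coarse filtration.

The set $Y_z=\{y\in W_ax:y'=z\}$ is an orbit of the stabilizer of $z$. For $y\in Y_z$ the group $W_y$ is the stabilizer of the vector $y-z$ in $W_z$, so it is a parabolic subgroup of $W_z$. Thus $C^z\simeq S\otimes_{S^{W_z}}S^{W_y}$ is the completed equivariant cohomology of a partial flag variety with fixed point set $Y_z$. List the points of $Y_z$ in order of nondecreasing height, and filter $C^z$ by the ideals of elements vanishing on initial segments of the list. This order refines the Bruhat order. By triangularity of the Schubert basis \cite{KK}, the successive quotients are free of rank one over $S$. We obtain a refinement
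$$
Q=Q_0\supset Q_1\supset\cdots\supset Q_k=0,\qquad Q_i/Q_{i+1}\simeq\Delta''(y_i).
$$
By (\ref{FDelta}) there are exact sequences
\begin{equation}\label{seq}
0\to\FF(Q_{i+1})\to\FF(Q_i)\to\Delta(y_i).
\end{equation}

We claim that the last map is surjective at primes of height at most two. This is clear wherever $\N$ is invertible. It remains to consider the factor of a collapsed edge over $R_\alpha$. In that factor each nonzero quotient of the coarse filtration is isomorphic to $P''$, so the coarse filtration splits. Since $y^+$ is higher than $y$, the refined filtration of $P''$ is
$$
0\to\Delta''(y^+)\to P''\to\Delta''(y)\to0.
$$
By Lemma \ref{subreg} (ii) this sequence remains exact after applying $\FF$. The claim follows.

Now use descending induction on $i$. If $\FF(Q_{i+1})$ has a Verma flag then it is free over $R$, and Lemma \ref{depth} shows that the last map in (\ref{seq}) is surjective. So $\FF(Q_i)$ has a Verma flag.
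\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Let $Q$ be as in Lemma \ref{flag} and put $M=\FF(Q)$. Choose an exact sequence $0\to M'\to A^k\to M\to0$. It gives an exact sequence
$$
0\to\Hom_A(M,\Delta(y))\to\Delta(y)^k\to\Hom_A(M',\Delta(y))\to\Ext^1_A(M,\Delta(y))\to0.
$$
The first term equals $\Hom_{A''}(Q,\Delta''(y))$, so it is projective over $R$. The last term vanishes at primes of height at most two by Lemma \ref{subreg}. By Lemma \ref{depth} it is zero. Hence $\Ext^1_A(M,X)=0$ for every module $X$ with a Verma flag.

It follows from (O2) that every homomorphism $M\to\Delta(y)$ factors through a projective module. The same is then true of every homomorphism from $M$ to a module $X$ with a Verma flag. Indeed, factor its composition with the top quotient of $X$ through a projective module, lift this factorization to $X$, subtract, and use induction on the length of the flag. Applying this to the identity map of $M$ we see that $M$ is projective. So $\N=\FF(A'')$ is projective.

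The two formulas in the theorem follow from (\ref{FDelta}), since $\FF$ is fully faithful. They imply that, up to shifts, the graded simple $A''$--modules correspond bijectively to the indecomposable graded summands of $\N$. If $x$ and $x'$ lie in the same facet then $A''=A'$, and the roles of $A$ and $A'$ can be exchanged. So they have the same number of graded simple modules up to shifts, and $\N$ is a generator. This completes the proof.
\end{proof}

\section{Verma orders associated to quantum groups}\label{qorders}

In this section we show that every block $U_\eta^\tau$ is a fiber of a Verma order.

Let $s$, $\Psi$ and $\k$ be as in the Introduction, with $\Psi_+=\Psi\cap\Phi_+$. By Proposition \ref{dkp} (iv) we may assume that $\pi(\eta)=s\exp e$ with $e\in\n$. Let $\CC_e$ be the residue field of $R$ at $e$.

\begin{proposition}\label{qorder}
If $x$ is a parameter of $U_\eta^\tau$ then there is a Verma order $A$ of type $x$ such that $A\otimes_R\CC_e=U_\eta^\tau$. The graded character of $\Delta(y)\otimes_R\CC_0$ has the form $e^y\theta$, where $\theta$ does not depend on $y$ and the sum of its coefficients is $\ell^D$.
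\end{proposition}

\begin{proof}
The formula $\xi\mapsto s\exp\xi$, $\xi\in\b$, defines a morphism $\Spec R\to B$. Indeed, a matrix element of $\exp\xi$ between weight vectors is homogeneous, so it is polynomial in the coordinates on $\n$. We lift this morphism to a homomorphism $Z_0\to R$ by
$$
K_\mu^\ell\mapsto\eta(K_\mu^\ell)e^{\mu(t)/2},
$$
where $t$ is the component of $\xi$ in $\t$. Put $U_R=U\otimes_{Z_0}R$. Then $U_R\otimes_R\CC_e=U_\eta$. We grade $U_R$ by $V$, dividing degrees in $U$ by $\ell$ and projecting them orthogonally to $V$. By Proposition \ref{dkp} (i) this agrees with the grading of $R$.

Since $G$ is simply connected, the stabilizers of $s$ and $\tau$ in $W_G$ are generated by reflections \cite{St}. By (\ref{param}) they are equal to $W$ and $W_x$. Use the coordinates $se^\zeta$ near $s$ and $\tau e^{\zeta/\ell}$ near $\tau$, where $\zeta\in{\rm Lie}\,T$. In these coordinates the local factor of $S\otimes_{\CC[T/W_G]}Z_1$ at $\tau$ is $C_x$. Let $A$ be the corresponding direct factor of $U_R$. Its fiber at $e$ is $U_\eta^\tau$.

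A regular prime of $R$ maps to a regular element of $G$. Indeed, ${\rm Ad}(s\exp\xi)-1$ is invertible on the quotient of $\g$ by the centralizer of $s$, and on that centralizer it has the same kernel as ${\rm ad}\,\xi$. So (O1) follows from Lemma \ref{azumaya}.

The subalgebra of $U_R$ generated by $U^0$ and $S$ is a product of copies of $S$. Since $\ell$ is odd, (\ref{HC}) identifies its characters $\Lambda$ with the points $\tau'e^{t/\ell}$, where $\tau'\in T$ and $\tau'^\ell=s$. For $\nu\in\ZZ\Phi$ let $\e^\nu\in T$ be the element on which $\mu$ takes the value $\e^{(\mu,\nu)}$. It follows from (\ref{param}) that
$$
w\tau=\tau\e^{2\ell(y-x)}\quad\mbox{for }y\in wx+\ZZ\Psi.
$$
Let $\Lambda_y$ be the character with $\tau'=w\tau$. Define $\Delta(y)$ as the quotient of $U_R$ by the left ideal generated by the $E_i$ and the $K_\mu-\Lambda_y(K_\mu)$, with the generator placed in degree $y$. This is an $A$--module on which $C_x$ acts through $\chi_y$. It has an $R$--basis of ordered monomials in the $F_\beta$ with exponents smaller than $\ell$. This gives the assertion about characters.

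Let $1_\Lambda$ be the idempotent corresponding to $\Lambda$. Filter $U_R1_\Lambda$ by the height of the monomials in the $E_\beta$. Since the $E_\beta^\ell$ vanish in $U_R$, we obtain after refinement a finite filtration by Verma modules whose top quotient has highest weight $\Lambda$. The sum of the modules $U_R1_\Lambda$ is $U_R$. Projecting to $A$ we obtain (O2).

The derivations in Proposition \ref{dkp} (ii) preserve the left ideal $\sum UE_i$ and send $U^0$ into it. So do their iterated commutators. For $\beta\in\Psi_+$ a suitable such commutator acts on $Z_0$ as the vector field of $X_\beta$, and $Z_0\to R$ intertwines this vector field with the adjoint action on $R$. We obtain a derivation $\partial_\beta$ of $U_R$ of degree $\beta$. It kills $S$ and $Z_1$ and preserves the left ideals defining the modules $\Delta(y)$. This proves (O3).

Finally, over $k_\alpha$ the only positive root of $\Phi$ which is trivial on $se^t$ is $\alpha$. So Proposition \ref{ajs} applies to $\overline\Delta_\alpha(y)$, with $j\equiv\ell\langle y,\alpha^\vee\rangle$ modulo $\ell$. If $\langle y,\alpha^\vee\rangle\in\ZZ$ then $\overline\Delta_\alpha(y)$ is simple. Otherwise write $y^+-y=j\alpha/\ell$ with $0<j<\ell$. The identity
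$$
1-e^{-\ell\alpha}=(1-e^{-j\alpha})+e^{-j\alpha}(1-e^{-(\ell-j)\alpha})
$$
shows that the kernel of $\overline\Delta_\alpha(y^+)\to L_\alpha(y^+)$ has the same character and the same highest weight as $L_\alpha(y)$. Hence it is isomorphic to $L_\alpha(y)$. The highest weights $\Lambda_y$ and $\Lambda_{y^+}$ are different. This proves (O4).
\end{proof}

\section{The noncommutative Springer resolution as a Verma order}

In this section we show, by reduction modulo a large prime, that $\A$ also gives a Verma order.

Let $G_\Psi$ be the simply connected group with Lie algebra $\k$, and let $\rho$ be the half--sum of the roots in $\Psi_+$. We identify $\k$ with its dual and normalize the equivalences below as in \cite{BMR}.

\begin{proposition}{\bf (\cite{BM}, Sections 1.5, 1.6 and 5.2; \cite{BMR}, Theorem 6.2.1 and its proof)}\label{bm}
There is a $G_\Psi\times\mathbb G_m$--equivariant vector bundle $\mathcal E$ on $\widetilde\k$, defined over $\ZZ$ with finitely many primes inverted, such that the algebra $\A=\End(\mathcal E)^{opp}$ has the following properties.

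(i) The functor $R\Hom(\mathcal E,\cdot)$ is an equivalence between the bounded derived categories of coherent sheaves on $\widetilde\k$ and of $\A$--modules.

(ii) Let $p$ be a large prime and ${\bf k}=\overline{\mathbb F}_p$. The completion of $U(\k_{\bf k})$ at the central character of the trivial module is Morita equivalent to the completion of $\A_{\bf k}$ at $0\in\k_{\bf k}$. This equivalence is linear over the center and respects the gradings by weights, the weights of $U(\k_{\bf k})$ being divided by $p$.

(iii) Let $L$ be a simple $U(\k_{\bf k})$--module with this central character, and let $d$ be the Hilbert polynomial of the corresponding complex on $\widetilde\k_{\bf k}$. If $\mu$ is an integral weight and $(\mu+\rho)/p$ lies in the fundamental alcove, then the translate $T_0^\mu L$ has dimension $p^{|\Psi_+|}d((\mu+\rho)/p)$.
\end{proposition}

\begin{proposition}\label{geom}
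For every sufficiently large prime $p$ the algebra $\A_R=\A\otimes_{\CC[\k]}R$ is a Verma order of type $x_0=\rho/p$. Its modules $\Delta(y)$ reduce modulo $p$ to the modules which correspond under Proposition \ref{bm} (ii) to the Verma modules of $U(\k_{\bf k})$.
\end{proposition}

\begin{proof}
The map $\widetilde\k\to\k\times_{\t/W}\t$ is an isomorphism over the set of regular elements. This gives (O1), with $n$ equal to the rank of $\mathcal E$. The preimage of the set $\b^{reg}$ of regular elements in $\b$ is a union of copies of $\b^{reg}$ labeled by $w\in W$. Restrict $\mathcal E^*$ to the copy labeled by $w$, and let $\Delta_w$ be its direct image in $\b$. This is an $\A$--module, reflexive over the ring of functions on $\b$ and equivariant for the Borel subgroup. Equivariance gives (O3).

All these objects are defined over a localization of $\ZZ$. After excluding finitely many primes we may assume the following.
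\begin{itemize}
\item The restriction of $\A$ to $\b$ and the modules $\Delta_w$ have no $p$--torsion, and the $\Delta_w$ remain reflexive modulo $p$.
\item At $0$ and at the geometric generic points of the root hyperplanes in $\t$, reduction modulo $p$ is a bijection on graded simple $\A$--modules and preserves the composition factors and the heads of the fibers of the $\Delta_w$.
\end{itemize}

Let $R_{\bf k}={\bf k}[[\t]]\otimes{\bf k}[\n]$. The construction of Section \ref{qorders} applies to $U(\k_{\bf k})$, with $p$ in place of $\ell$, the $p$--center in place of $Z_0$ and the Artin--Schreier map in place of the $\ell$--th power map. Proposition \ref{ajs} is proved in \cite{AJS} in this case as well. We obtain a graded $R_{\bf k}$--algebra $A_p$ with Verma modules $\Delta_p(y)$, $y\in W_ax_0$, satisfying (O2) and (O4).

Restrict the equivalence of Proposition \ref{bm} (ii) to $\b$ and take the sums of the weight spaces. This gives a graded Morita equivalence between $A_p$ and $\A\otimes R_{\bf k}$. At regular primes the image of $\Delta_p(wx_0)$ and the module $\Delta_w\otimes R_{\bf k}$ split the same Azumaya algebra. As in Proposition \ref{glue}, the homomorphisms between them form a free module with one homogeneous generator. This generator is an isomorphism because both modules are reflexive. Thus they differ by a shift of grading.

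We define $\Delta(wx_0)$ by applying this shift to $\Delta_w$, and we extend the definition to $W_ax_0$ by further shifts. The modules $\Delta(y)$ and the restriction of $\A$ to $\b$ are free at the origin modulo $p$, so they are free at the origin in characteristic zero. Being graded, they are free over $R$. Property (O4) holds by the choice of $p$.

It remains to prove (O2). Let $\mathbb O$ be the ring of Witt vectors of $\bf k$ and put $R_{\mathbb O}=\mathbb O[[\t]]\otimes_{\mathbb O}\mathbb O[\n]$. The projective $A_p$--modules constructed in the proof of Proposition \ref{qorder} have graded flags $Q_0\supset Q_1\supset\cdots$. The quotients $Q_i/Q_{i+1}$ are shifted Verma modules whose generators have nondecreasing heights. Hence $\Ext^1(Q_i,Q_i/Q_{i+1})$ vanishes in degree $0$. Indeed, consider a graded extension of two Verma modules in which the generator of the submodule is not higher than that of the quotient. Any lift of the latter to a homogeneous weight vector is a highest weight vector, so the extension splits.

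Transport the flag to $\A\otimes R_{\bf k}$ and lift $Q_0$ to a graded projective $\A\otimes R_{\mathbb O}$--module. Suppose that $Q_i$ has been lifted to a module which is free over $R_{\mathbb O}$. By the Nakayama lemma the corresponding $\Ext^1$ group over $R_{\mathbb O}$ vanishes in degree $0$. So the surjection $Q_i\to Q_i/Q_{i+1}$ lifts to a surjection onto a shift of some $\Delta_w\otimes R_{\mathbb O}$, and its kernel lifts $Q_{i+1}$. Thus the whole flag lifts. A graded projective generator lifts to a projective generator. Extending scalars along an embedding $\mathbb O\to\CC$ we obtain (O2).
\end{proof}

\section{Simple modules and their dimensions}

In this section we prove Theorem \ref{main}.

Let $M_w$, $w\in W$, be the graded simple quotient of $\overline\Delta(wx_0)=\Delta(wx_0)\otimes_R\CC_0$ for the Verma order $\A_R$. As one sees modulo $p$, these are all the simple $\A_0$--modules. Denote by $\mathcal F_w$ and $d_w$ the corresponding complexes and Hilbert polynomials.

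\begin{lemma}\label{dims}
Let $p$ be sufficiently large and let $x\in V$. Let $\mathcal T$ be an exact functor from graded $\A_0$--modules to finite--dimensional graded vector spaces which commutes with shifts. Suppose that $\mathcal T\overline\Delta(vx_0)$ has character $e^{vx}\theta$ for all $v\in W$, where the sum of the coefficients of $\theta$ is $a\neq0$. Then $\dim\mathcal TM_w=a\,d_w(x)$.
\end{lemma}

\begin{proof}
The matrix of graded multiplicities $[\overline\Delta(vx_0):M_w]$ is the same as in characteristic $p$. It is therefore the identity matrix plus terms $e^\nu$ with $\nu$ of negative height. Substitute $e^{z\hgt\nu}$ for $e^\nu$. The resulting matrix has an inverse $(a_{wv}(z))$ with meromorphic entries. Up to multiplication of rows and columns by exponentials it does not depend on $p$. So the orders of its poles at $z=0$ do not depend on $p$ either.

Let $\delta_w(x)$ be the constant term at $z=0$ of
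$$
\sum_{v\in W}a_{wv}(z)e^{z\hgt(vx)}.
$$
It is a polynomial in $x$ whose degree is bounded independently of $p$. The product of this sum with $\theta$ is the character of $\mathcal TM_w$. Since $a\neq0$, the sum is regular at $z=0$, and $\dim\mathcal TM_w=a\,\delta_w(x)$.

The same calculation applies in characteristic $p$ to the translation functors $T_0^\mu$, which send the baby Verma module of highest weight $v\cdot0$ to that of highest weight $v\cdot\mu$ (see \cite{J}, Chapter II.9). By Proposition \ref{bm} (iii) the polynomials $\delta_w$ and $d_w$ agree at all points $(\mu+\rho)/p$ of the alcove. Their degrees are bounded, so they coincide for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider two blocks with the same $\Psi$, the same nilpotent orbit and parameters in the same facet. By Propositions \ref{dkp} (iv) and \ref{qorder} they are the fibers of two Verma orders at the same point $e\in\n$. Theorem \ref{comp} gives an $R$--linear Morita equivalence of the orders, and hence a Morita equivalence of the fibers. For the group $G_\Psi$ the equations (\ref{param}) have a solution $\tau$ for the given $x$, and $\tau^\ell$ is central. This proves (i).

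Now apply Theorem \ref{comp} to the order $\A_R$ of type $x_0$ and to the order $A'$ of type $x$ given by Proposition \ref{qorder}. If $x$ is in the interior of the alcove we obtain (ii).

In general $\N_e=\N\otimes_R\CC_e$ is a projective $\A_e$--module, and
\begin{equation}\label{corner}
\End_{\A_e}(\N_e)^{opp}=U_\eta^\tau\otimes_{S^{W_x}}S.
\end{equation}
Hence the exact functor $\mathcal T_e=\Hom_{\A_e}(\N_e,\cdot)$ is a bijection from the simple $\A_e$--modules which it does not kill onto the simple modules of the algebra (\ref{corner}). The maximal ideals of $S^{W_x}$ and $S$ generate nilpotent ideals in $U_\eta^\tau$ and in (\ref{corner}), with the same quotient. So these two algebras have the same simple modules, and primitive idempotents of the first remain primitive in the second. Since $S$ is free of rank $|W_x|$ over $S^{W_x}$, the Cartan invariants of (\ref{corner}) are $|W_x|$ times those of $U_\eta^\tau$. They are also equal to the corresponding $c_{bb'}$.

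It remains to compute $\dim\mathcal T_eM_b$, where $M_b$ is the simple $\A_e$--module labeled by $b$. By Theorem \ref{comp} and Proposition \ref{qorder} the functor $\mathcal T_0$ satisfies the assumptions of Lemma \ref{dims} with $a=\ell^D$. So $\dim\mathcal T_0M_w=\ell^Dd_w(x)$. Let $\mathcal E_w$ be the indecomposable summand of $\mathcal E$ which corresponds to the graded projective cover of $M_w$. This projective cover occurs in $\N$, up to shifts, $\ell^Dd_w(x)$ times. Therefore
$$
\dim\mathcal T_eM_b=\ell^D\sum_{w\in W}d_w(x)\,\chi(\mathcal E_w,\mathcal F_b),
$$
where $\chi(\cdot,\cdot)$ is the Euler form.

By Proposition \ref{bm} (i) the classes $[\mathcal E_w]$ are dual to the classes $[\mathcal F_w]$ with respect to the Euler form. They form a basis of the rational Grothendieck group of $\widetilde\k$, which has dimension $|W|$. Hence $[\mathcal O(-\mu)]=\sum_wd_w(\mu)[\mathcal E_w]$ for every integral weight $\mu$. Pairing with $\mathcal F_b$ we obtain an identity of polynomials,
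$$
d_b=\sum_{w\in W}\chi(\mathcal E_w,\mathcal F_b)\,d_w.
$$
Thus $\dim\mathcal T_eM_b=\ell^Dd_b(x)$. This completes the proof.
\end{proof}

Since $\N$ is graded, the equivalences above respect the gradings defined by any subtorus of the maximal torus of $G_\Psi$ which fixes $e$. So they also identify the graded multiplicities which appear in the refined form of Lusztig's conjecture.

As an illustration, let $G$ be of type $G_2$ and let $s$ be an element of order three with $\k=\mathfrak{sl}_3$. Let $e\in\k$ be subregular. The class of $s\exp e$ is exceptional and has dimension $10$. The Springer fiber of $e$ is a union of two projective lines, and the polynomials $d_b$ are the three barycentric coordinates on the alcove,
$$
x_1=\langle x,\alpha_1^\vee\rangle,\qquad x_2=\langle x,\alpha_2^\vee\rangle,\qquad 1-x_1-x_2,
$$
where $\alpha_1,\alpha_2$ are the simple roots of $\Psi$. A parameter of a block is thus given by three nonnegative integers with sum $\ell$. The block has one simple module, of dimension $\ell^5a$, for each nonzero entry $a$ of this triple.

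\end{document}
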